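\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath}
\usepackage[breaklinks]{hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbf X}
\newcommand{\Y}{\mathbf Y}
\newcommand{\g}{\mathsf g}
\newcommand{\e}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\vr}{\mathrm{vr}}
\newcommand{\CC}{\mathcal C}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Failure of John's theorem in the sphere compactum}
\author{Claude}
\date{Autonomous unpublished manuscript}

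\begin{abstract}
Let $\X,\Y$ be $n$-dimensional normed spaces. Naor showed that, up to constant factors, the bi-Lipschitz distance between their unit spheres lies between their Banach--Mazur distance and its square. We prove that the square is sharp, even when $\Y$ is Euclidean. In particular, some unit sphere has bi-Lipschitz distance at least a constant multiple of $n/\sqrt{\log n}$ from $S^{n-1}$. This is optimal up to the logarithmic factor, and it contrasts with the bound $\sqrt n$ of John's theorem. Nevertheless, we prove that any two unit spheres are at distance at most $n^{3/2+o(1)}$, improving the bound $O(n^2)$. We also show that the spheres of two independent Gluskin bodies are typically at distance of order $n$, and we evaluate the distance between the spheres of $\ell_p^n$ and $\ell_q^n$.
\end{abstract}

\maketitle

\section{Introduction}

Write $B_\X$ and $S_\X$ for the unit ball and the unit sphere of a real normed space $\X$, and put $S^{n-1}=S_{\ell_2^n}$. Each sphere carries the metric of the ambient norm. For spaces $\X,\Y$ of the same finite dimension, $d_\BM(\X,\Y)$ is their Banach--Mazur distance, and $d_\Lip(S_\X,S_\Y)$ is the infimum of $\|F\|_\Lip\|F^{-1}\|_\Lip$ over all bijections $F:S_\X\to S_\Y$. The following comparison is from~\cite[Section~2.1]{Nao21}.

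\begin{theorem}[\cite{Nao21}]\label{thm:naor}
If $\dim(\X)=\dim(\Y)<\infty$, then
\begin{equation}\label{eq:naor}
\frac19 d_\BM(\X,\Y)\le d_\Lip(S_\X,S_\Y)\le 4d_\BM(\X,\Y)^2.
\end{equation}
\end{theorem}

Theorem~\ref{thm:naor} arose from an attempt to transfer Bourgain's almost extension theorem~\cite{Bou87} between isomorphic spaces. It led Naor to introduce the \emph{sphere compactum}, which is the set of unit spheres of $n$-dimensional normed spaces under $d_\Lip$. He asked whether the square in~\eqref{eq:naor} is needed, and what becomes in this setting of the basic theorems on the Banach--Mazur compactum: John's theorem~\cite{Joh48}, Gluskin's theorem~\cite{Glu81}, and the evaluation of $d_\BM(\ell_p^n,\ell_q^n)$ in~\cite{GKM66}.

Our first result answers the first question, and it determines the analogue of John's theorem up to a factor of order $\sqrt{\log n}$.\footnote{We write $P\lesssim Q$ or $Q\gtrsim P$ if $P/Q$ is bounded above by a universal constant, and $P\asymp Q$ if also $Q\lesssim P$. The letter $C$ stands for a universal constant whose value may change. Throughout, $n\ge 2$.} It involves two classical parameters of $\X=(\R^n,\|\cdot\|_\X)$. The type $2$ constant $T_2(\X)$ is the least $T$ such that $\E\|\sum_i\e_iv_i\|_\X^2\le T^2\sum_i\|v_i\|_\X^2$ for all finite families $\{v_i\}\subset\X$, where the $\e_i$ are independent uniform signs. The volume ratio $\vr(\X)$ is the minimum of $(\vol(B_\X)/\vol(\mathcal E))^{1/n}$ over the ellipsoids $\mathcal E\subset B_\X$.

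\begin{theorem}\label{thm:john}
Every $n$-dimensional normed space $\X$ satisfies
\begin{equation}\label{eq:product}
d_\Lip(S^{n-1},S_\X)\ge \frac19\, T_2(\X)\,\vr(\X).
\end{equation}
Moreover, the following statements hold.
\begin{enumerate}
\item For every $n$ there is an $n$-dimensional space $\X$ with $d_\Lip(S^{n-1},S_\X)\gtrsim n/\sqrt{\log n}$.
\item For every integer $m\ge2$ there is a space $\X$ of dimension $n\asymp m\log m$ such that
$$
d_\BM(\ell_2^n,\X)=\sqrt m\qquad\text{and}\qquad d_\Lip(S^{n-1},S_\X)\asymp m.
$$
\end{enumerate}
\end{theorem}

By John's theorem and~\eqref{eq:naor}, we always have $d_\Lip(S^{n-1},S_\X)\le 4n$. The best previous lower bound on the maximum over $\X$ that we know of has order $\sqrt n\log n$; it follows from~\cite{CCW26} and a comparison of volumes (see Section~\ref{sec:lp}).

Gluskin's theorem and~\eqref{eq:naor} place the diameter of the sphere compactum between constant multiples of $n$ and $n^2$. In the linear theory, the optimal upper bound comes from passing through Euclidean space. Theorem~\ref{thm:john} shows that for spheres this route cannot give a bound better than $n^{2-o(1)}$. Nevertheless, the diameter is much smaller.

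\begin{theorem}\label{thm:diam}
There is a universal constant $C$ such that any two $n$-dimensional normed spaces satisfy
$$
d_\Lip(S_\X,S_\Y)\lesssim n^{\frac32}(\log n)^{C}.
$$
\end{theorem}

Next, let $\g_1,\ldots,\g_m$ be independent standard Gaussian vectors in $\R^n$, where $m=\lambda n$. The \emph{Gluskin space} that they generate has the unit ball
$$
\mathrm{conv}\Big\{\pm e_1,\ldots,\pm e_n,\pm\frac{\g_1}{\sqrt n},\ldots,\pm\frac{\g_m}{\sqrt n}\Big\}.
$$
We fix the integer $\lambda$ to be a universal constant for which Gluskin's theorem holds; thus two independent such spaces have Banach--Mazur distance $\gtrsim n$ with probability $1-o(1)$ (see~\cite{Glu81,MT03}).

\begin{theorem}\label{thm:gluskin}
If $\X,\Y$ are independent Gluskin spaces, then with probability $1-o(1)$,
$$
d_\Lip(S^{n-1},S_\X)\asymp\sqrt n\qquad\text{and}\qquad d_\Lip(S_\X,S_\Y)\asymp n.
$$
\end{theorem}

So the sphere in part~(1) of Theorem~\ref{thm:john} is almost as far from $S^{n-1}$ as two Gluskin spheres are from each other. For the classical spaces, we recall from~\cite{GKM66} that if $1\le p<q\le\infty$, then
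\begin{equation}\label{eq:GKM}
d_\BM(\ell_p^n,\ell_q^n)\asymp\begin{cases} n^{\frac1p-\frac1q}&\text{if } q\le 2\text{ or }p\ge 2,\\ \max\big\{n^{\frac1p-\frac12},n^{\frac12-\frac1q}\big\}&\text{if }p<2<q.\end{cases}
\end{equation}

\begin{theorem}\label{thm:lp}
If $1\le p<q\le\infty$, then
$$
d_\BM(\ell_p^n,\ell_q^n)\lesssim d_\Lip(S_{\ell_p^n},S_{\ell_q^n})\lesssim \min\{q,\log n\}\, d_\BM(\ell_p^n,\ell_q^n).
$$
When $q=\infty$, the upper bound is sharp up to a factor that depends only on $p$.
\end{theorem}

Theorem~\ref{thm:lp} determines the order of growth for every fixed $p$ and $q$. Of the questions on the sphere compactum in~\cite{Nao21}, the diameter is the only one whose exponent we do not determine. We obtain no new bounds on the Lipschitz extension moduli that are surveyed there.

\subsection*{Roadmap} Section~\ref{sec:hom} passes between maps of spheres and homogeneous maps, and it discusses earlier work and open questions. Theorem~\ref{thm:john} is proved in Section~\ref{sec:john} and Theorem~\ref{thm:diam} in Section~\ref{sec:diam}. Theorems~\ref{thm:gluskin} and~\ref{thm:lp} are proved in Section~\ref{sec:examples}. Sections~\ref{sec:john} and~\ref{sec:diam} can be read in either order.

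\section{Linear maps versus maps of spheres}\label{sec:hom}

From now on all spaces are $\R^n$ with some norm, $|\cdot|$ is the Euclidean norm, $B_2^n$ is its unit ball, and $\g$ is a standard Gaussian vector. Dual spaces are identified with $\R^n$ through the scalar product. We will use the elementary estimate
\begin{equation}\label{eq:normalize}
\Big\|\frac{x}{\|x\|}-\frac{y}{\|y\|}\Big\|\le\frac{2\|x-y\|}{\max\{\|x\|,\|y\|\}},
\end{equation}
which holds for nonzero vectors in any normed space. The next two lemmas are standard.

\begin{lemma}\label{lem:extend}
Let $F:S_\X\to S_\Y$ be an $L$-Lipschitz bijection. Put $\widetilde F(x)=\|x\|_\X F(x/\|x\|_\X)$ and $\widetilde F(0)=0$. Then $\widetilde F:\X\to\Y$ is a norm-preserving $3L$-Lipschitz homeomorphism.
\end{lemma}

\begin{proof}
By~\eqref{eq:normalize} the Lipschitz constant of $\widetilde F$ is at most $2L+1$, and $L\ge1$ since both spheres have diameter $2$. By compactness $F^{-1}$ is continuous, and hence so is $\widetilde F^{-1}$.
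\end{proof}

For a locally Lipschitz self-map $G$ of $\R^n\setminus\{0\}$, denote
$$
\mathsf L(G;\X,\Y)\eqdef\operatorname*{ess\,sup}_{x}\frac{\|x\|_\X}{\|G(x)\|_\Y}\,\|G'(x)\|_{\X\to\Y}.
$$

\begin{lemma}\label{lem:radial}
Let $G$ be a bijection of $\R^n\setminus\{0\}$ that is positively homogeneous of some positive degree. Suppose that $G$ and $G^{-1}$ are locally Lipschitz. Then
$$
d_\Lip(S_\X,S_\Y)\le\big(1+2\mathsf L(G;\X,\Y)\big)\big(1+2\mathsf L(G^{-1};\Y,\X)\big).
$$
\end{lemma}

\begin{proof}
The map $x\mapsto\|x\|_\X G(x)/\|G(x)\|_\Y$ is a norm-preserving bijection, and its inverse is obtained from $G^{-1}$ in the same way. It extends continuously to the origin and is locally Lipschitz elsewhere. By~\eqref{eq:normalize}, its derivative has norm at most $1+2\mathsf L(G;\X,\Y)$ almost everywhere. So this number bounds its Lipschitz constant. The inverse is treated symmetrically.
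\end{proof}

When $G$ is a linear isomorphism, both quantities $\mathsf L$ equal $\|G\|\cdot\|G^{-1}\|$. This is the source of the square in~\eqref{eq:naor}. All of our upper bounds replace the linear map by a nonlinear one.

The lower bound rests on the following difference between the two compacta. A linear map can be rescaled separately on each summand of a direct sum, so the distance of an $\ell_2$-sum to Euclidean space is the largest of the distances of its summands. A map between spheres cannot be rescaled. We will see that a summand $\ell_1^m$ forces one of its two Lipschitz constants to be $\gtrsim\sqrt m$, however large the other summands are. Those other summands can then make the second Lipschitz constant large. In particular, one cannot remove the quadratic loss from the transfer argument of~\cite{Nao21} by choosing a better bi-Lipschitz identification of the spheres.

The closest earlier work is due to Cheng, Cheng and Wang~\cite{CCW26}. They proved that the least Lipschitz constant of a homeomorphism from $S_{\ell_\infty^n}$ onto $S^{n-1}$ is $(\frac12+o(1))\log n$, with no requirement on the inverse. Their lower bound uses a topological argument to find a translate of a product measure whose image has mean zero, followed by a Poincar\'e inequality. Lemma~\ref{lem:type} below applies their method to the discrete cube, where the relevant inequality goes back to Enflo~\cite{Enf69}. Their upper bound, like ours in Section~\ref{sec:lp}, uses maps that act coordinatewise.

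\begin{question}
Is the diameter of the sphere compactum $n^{1+o(1)}$? We know no lower bound better than the one that follows from Gluskin's theorem, and we have no reason to expect that the exponent in Theorem~\ref{thm:diam} is sharp.
\end{question}

\begin{question}
Is $d_\Lip(S^{n-1},S_\X)=o(n)$ uniformly over all $n$-dimensional spaces $\X$?
\end{question}

\section{Two obstructions that multiply}\label{sec:john}

We will bound the two Lipschitz constants of a map between spheres by unrelated arguments.

\begin{lemma}\label{lem:volume}
If there is an $L$-Lipschitz bijection $F:S_\X\to S_\Y$, then
$$
\vol(B_\Y)\le(3L)^n\,\vol(B_\X)\max\big\{|\det T|:\ \|T\|_{\X\to\Y}\le1\big\}.
$$
In particular, if $\X=\ell_2^n$, then $3L\ge\vr(\Y)$.
\end{lemma}

\begin{proof}
The map $\widetilde F$ of Lemma~\ref{lem:extend} takes $B_\X$ onto $B_\Y$, and $\|\widetilde F'\|_{\X\to\Y}\le3L$ almost everywhere. It remains to apply the area formula.
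\end{proof}

\begin{lemma}\label{lem:type}
If there is an $L$-Lipschitz bijection $F:S_\X\to S^{n-1}$, then $3L\ge T_2(\X)$.
\end{lemma}

\begin{proof}
Fix $v_1,\ldots,v_k\in\X$ and put $Z=\sum_i\e_iv_i$. Define a continuous map $M:\R^n\to\R^n$ by
$$
M(y)\eqdef\E\big[\widetilde F\big(\widetilde F^{-1}(y)+Z\big)\big].
$$
Then $|y-M(y)|\le3L\,\E\|Z\|_\X$ for every $y$. By Brouwer's theorem, $y\mapsto y-M(y)$ has a fixed point. Thus there is $a\in\X$ with $\E[\widetilde F(a+Z)]=0$.

Every Hilbert space-valued function $\varphi$ on $\{-1,1\}^k$ satisfies the Poincar\'e inequality
$$
\E|\varphi-\E\varphi|^2\le\frac14\sum_{i=1}^k\E|\varphi(\e)-\varphi(\e^{(i)})|^2,
$$
where $\e^{(i)}$ is $\e$ with the $i$th sign reversed. Apply it to $\varphi=\widetilde F(a+Z)$, which has mean zero. Since $\widetilde F$ preserves norms,
$$
\E\|a+Z\|_\X^2=\E|\widetilde F(a+Z)|^2\le9L^2\sum_{i=1}^k\|v_i\|_\X^2.
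$$
Finally, $\E\|Z\|_\X^2\le\E\|a+Z\|_\X^2$ by convexity and the symmetry of $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:john}]
Applying Lemma~\ref{lem:type} to $F:S_\X\to S^{n-1}$ and Lemma~\ref{lem:volume} to $F^{-1}$ gives~\eqref{eq:product}. For positive integers $m,r,s$, write $n=m+rs$ and let $\X$ be the $\ell_2$-sum of one copy of $\ell_1^m$ and $r$ copies of $\ell_\infty^s$. The basis of $\ell_1^m$ shows that $T_2(\X)\ge\sqrt m$.

To bound $\vr(\X)$, suppose that $\|T\|_{\ell_2^n\to\X}\le1$. The rows of $T$ that correspond to the copies of $\ell_\infty^s$ have length at most $1$. The remaining rows $\rho_1,\ldots,\rho_m$ satisfy $\sum_i|\rho_i|^2=\E|\sum_i\e_i\rho_i|^2\le1$. By Hadamard's inequality and the arithmetic--geometric mean inequality, $|\det T|\le m^{-m/2}$.

Any norm on $\R^k$ with unit ball $B$ satisfies $\int e^{-\|x\|^2}\,\mathrm dx=\pi^{k/2}\vol(B)/\vol(B_2^k)$. Hence the ratio $\vol(B)/\vol(B_2^k)$ is multiplicative under $\ell_2$-sums. Since $B_{\ell_1^m}\supseteq m^{-1/2}B_2^m$ and $\vol(B_2^s)\le(2\pi e/s)^{s/2}$,
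$$
\frac{\vol(B_\X)}{\vol(B_2^n)}\ge m^{-\frac m2}\Big(\frac{2s}{\pi e}\Big)^{\frac{rs}2}.
$$
It follows that $\vr(\X)\gtrsim s^{rs/(2n)}$. Therefore~\eqref{eq:product} yields
\begin{equation}\label{eq:family}
d_\Lip(S^{n-1},S_\X)\gtrsim\sqrt{ms}\cdot s^{-\frac m{2n}}.
\end{equation}
The last factor in~\eqref{eq:family} is at least $e^{-1/2}$ whenever $m\log s\le n$.

For part~(1) we may assume that $n$ is large, and we take $m=\lfloor n/\log n\rfloor$, $r=1$ and $s=n-m$. For part~(2) we take $s=m$ and $r=\lceil\log m\rceil$. Every summand is then at distance $\sqrt m$ from Euclidean space, so $d_\BM(\ell_2^n,\X)=\sqrt m$. The lower bound in part~(2) is~\eqref{eq:family}, and the upper bound is~\eqref{eq:naor}.
\end{proof}

\section{Deformation along Minkowski sums}\label{sec:diam}

A random rotation makes two well-positioned norms agree up to a factor of about $\sqrt n$. Radial projection then costs about $n$ in each direction, but it does so only on the two cones where one norm is much larger than the other. We will replace it on those cones by a flow along the boundaries of Minkowski sums. The derivative of the flow is controlled by the following condition.

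\begin{definition}\label{def:adapted}
Two norms $\|\cdot\|_\X,\|\cdot\|_\Y$ on $\R^n$ are \emph{$\beta$-adapted} if the following holds, together with its counterpart in which $\X$ and $\Y$ are exchanged:
\begin{gather}
\max\big\{\E\|\g\|_\X^2,\ \E\|\g\|_{\X^*}^2\big\}\le\beta^2,\label{eq:gauss}\\
\forall z,v\in\R^n,\qquad\|z+v\|_\Y^2+\|z-v\|_\Y^2\le2\|z\|_\Y^2+2\beta^2\|v\|_\X^2.\label{eq:smooth}
\end{gather}
\end{definition}

Taking $z=0$ in~\eqref{eq:smooth} shows that each of the two norms is at most $\beta$ times the other. The same then holds for their duals, and $\beta\ge1$. Also, if $\E\|\g\|^2\le\beta^2$, then every $\zeta$ in the dual unit ball has $|\zeta|^2=\E\langle\zeta,\g\rangle^2\le\beta^2$; equivalently, $\|\cdot\|\le\beta|\cdot|$.

\begin{proposition}\label{prop:position}
Any two $n$-dimensional normed spaces are at Banach--Mazur distance $O(\log n)$ from spaces whose norms are $\beta$-adapted, where $\beta\lesssim\sqrt n(\log n)^C$.
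\end{proposition}

\begin{proposition}\label{prop:flow}
If the norms of $\X$ and $\Y$ are $\beta$-adapted, then $d_\Lip(S_\X,S_\Y)\lesssim\beta^3$.
\end{proposition}

Theorem~\ref{thm:diam} follows from these propositions and the upper bound in~\eqref{eq:naor}.

\subsection{A position for a pair of spaces}

For a bounded symmetric set $K\subset\R^n$, put $w(K)=\E\sup_{x\in K}\langle\g,x\rangle$ and $\mathrm{rad}(K)=\sup_{x\in K}|x|$. We need the following classical facts; see~\cite{TJ89,AGM15}.
\begin{itemize}
\item (Figiel--Tomczak-Jaegermann~\cite{FTJ79} and Pisier~\cite{Pis82}.) Every $n$-dimensional normed space has a linear position in which~\eqref{eq:gauss} holds with $\beta$ replaced by $b\eqdef C\sqrt{n\log n}$.
\item (Chevet's inequality for rotations; see~\cite{BG81,MP81}.) If $U\in O(n)$ is Haar distributed and $K,K'$ are bounded symmetric sets, then
$$
\E\sup_{x\in K,\,y\in K'}\langle Ux,y\rangle\lesssim\frac{w(K)\,\mathrm{rad}(K')+\mathrm{rad}(K)\,w(K')}{\sqrt n}.
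$$
\item (Sudakov's inequality and its dual~\cite{PTJ86}.) Let $K$ be a symmetric convex body and $k\ge1$. Then $K$ is covered by at most $e^k$ Euclidean balls of radius $Cw(K)/\sqrt k$ with centers in $K$. Also, $B_2^n$ is covered by at most $e^k$ translates of $(Cw(K)/\sqrt k)K^\circ$.
\item (See~\cite{BCL94}.) If $p\ge2$, then $\|x+y\|_p^2+\|x-y\|_p^2\le2\|x\|_p^2+2(p-1)\|y\|_p^2$.
\end{itemize}
The last step of the next proof combines the usual chaining decomposition with the smoothness of $\ell_p$. The idea of renorming to obtain an inequality like~\eqref{eq:smooth} goes back to Pisier~\cite{Pis75}.

\begin{proof}[Proof of Proposition~\ref{prop:position}]
Put $\X$ and $\Y$ in the position of the first fact. Then $B_\X,B_{\X^*},B_\Y,B_{\Y^*}$ all have $w\le b$ and $\mathrm{rad}\le b$. We claim that after rotating $\X$ we have, for some $1\le\kappa\lesssim(\log n)^{3/2}$,
\begin{equation}\label{eq:chevet}
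\forall t>0,\quad\forall x\in B_\X\cap tB_2^n,\quad\forall\eta\in B_{\Y^*}\cap tB_2^n,\qquad\langle x,\eta\rangle\le\kappa t,
\end{equation}
as well as the same statement with $\X$ and $\Y$ exchanged. For each $t$, Chevet's inequality bounds the expected supremum in either statement by $Cbt/\sqrt n$. Divide by $t$, sum over the powers of $2$ in $[1,2b]$, and choose a rotation for which the sum is at most its mean. This proves the claim for those $t$. It follows for all $t\ge1$ after doubling $\kappa$, and it is trivial for $t\le1$.

Taking $t=b$ shows that each of the two norms is at most $D\eqdef\kappa b$ times the other. By duality, \eqref{eq:chevet} also gives
\begin{equation}\label{eq:split}
B_{\Y^*}\cap tB_2^n\subset\kappa t\,(B_\X\cap tB_2^n)^\circ\subset\kappa tB_{\X^*}+\kappa B_2^n.
\end{equation}
Fix $k\ge1$ and put $t=Cb/\sqrt k$. By Sudakov's inequality, $B_{\Y^*}$ is covered by $e^k$ translates of $2(B_{\Y^*}\cap tB_2^n)$. By its dual, $B_2^n$ is covered by $e^k$ translates of $tB_{\X^*}$. Hence, by~\eqref{eq:split}, $B_{\Y^*}$ is covered by $e^{2k}$ translates of $4\kappa tB_{\X^*}$. So there is $\gamma\asymp D$, with $\gamma\ge D$, such that for every integer $i\ge0$ some set $T_i\subset B_{\Y^*}$ with $\log|T_i|\le2^{i+1}$ is $\gamma2^{-i/2}$-dense in $B_{\Y^*}$ for the norm of $\X^*$.

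Choose $I\asymp\log n$ with $\gamma2^{-I/2}\le1/(2D)$. Put $V_0=T_0$, and for $1\le i\le I$ put
$$
V_i\eqdef\big\{\eta-\eta':\ \eta\in T_i,\ \eta'\in T_{i-1},\ \|\eta-\eta'\|_{\X^*}\le3\gamma2^{-i/2}\big\}.
$$
Then $\log|V_i|\le p_i\eqdef2^{i+2}$. By telescoping, each element of $B_{\Y^*}$ belongs to $V_0+\cdots+V_I+\frac12B_{\Y^*}$. Define
$$
q_i(z)\eqdef\Big(\sum_{\eta\in V_i}|\langle\eta,z\rangle|^{p_i}\Big)^{\frac1{p_i}}\qquad\text{and}\qquad\|z\|_{\Y'}\eqdef\Big(\sum_{i=0}^Iq_i(z)^2\Big)^{\frac12}.
$$
Since $q_i(z)$ is between $\max_{\eta\in V_i}|\langle\eta,z\rangle|$ and $e$ times this maximum,
$$
\sum_{i=0}^Iq_i(z)\ge\frac12\|z\|_\Y,\qquad q_i(z)\le2e\|z\|_\Y,\qquad q_i(z)\le3e\gamma2^{-i/2}\|z\|_\X.
$$
The first two estimates show that $\|\cdot\|_{\Y'}$ and $\|\cdot\|_\Y$ are within a factor $O(\sqrt{\log n})$ of each other. The third estimate and the smoothness of $\ell_{p_i}$ give
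$$
\|z+v\|_{\Y'}^2+\|z-v\|_{\Y'}^2-2\|z\|_{\Y'}^2\le2\sum_{i=0}^Ip_iq_i(v)^2\lesssim D^2(\log n)\|v\|_\X^2.
$$
Construct $\X'$ from $\X$ in the same way. Then the norms of $\X'$ and $\Y'$ are $\beta$-adapted with $\beta\lesssim D\log n$.
\end{proof}

\subsection{Smoothing a norm}

We will smooth by convolution, as in Begun's proof~\cite{Beg99} of the almost extension theorem. Randomizing the scale of the Gaussian lets us restore homogeneity at no cost.

\begin{lemma}\label{lem:smoothing}
Let $\|\cdot\|$ be a norm on $\R^n$ with $\E\|\g\|^2\le\beta^2$. There is a norm $N$ that is $C^\infty$ away from the origin, satisfies $\frac12\|\cdot\|\le N\le\|\cdot\|$, and obeys
\begin{equation}\label{eq:hess1}
\forall x\ne0,\ \forall u,v\in\R^n,\qquad|\langle\nabla^2N(x)u,v\rangle|\lesssim\frac{\beta\,|u|\,\|v\|}{N(x)}.
\end{equation}
If also $\|\cdot\|=\|\cdot\|_\Y$ satisfies~\eqref{eq:smooth}, then
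\begin{equation}\label{eq:hess2}
\langle\nabla^2N(x)v,v\rangle\lesssim\frac{\beta^2\|v\|_\X^2}{N(x)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta$ be uniform on $[0,1]$ and independent of $\g$. Put $W=e^{-\theta}\g/\beta$ and $f(x)=\E\|x+W\|^2$. The function $f$ is smooth, even and convex, and $\|x\|^2\le f(x)\le(\|x\|+1)^2$. Let $N$ be the norm whose unit ball is $\{f\le4\}$. Then $\frac12\|\cdot\|\le N\le\|\cdot\|$.

By homogeneity we may assume that $N(x)=1$, so that $f(x)=4$ and $\|x\|\le2$. By convexity, $\langle\nabla f(x),x\rangle\ge f(x)-f(0)\ge3$. Hence $N$ is smooth away from the origin, by the implicit function theorem. Differentiating the identity $f(y/N(y))=4$ twice at $y=x$ gives
\begin{equation}\label{eq:gauge}
\langle\nabla^2N(x)u,v\rangle=\frac{\langle\nabla^2f(x)\Pi u,\Pi v\rangle}{\langle\nabla f(x),x\rangle},\qquad\text{where}\quad\Pi u\eqdef u-\langle\nabla N(x),u\rangle x.
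\end{equation}

Let $\phi_v$ be the derivative of $\|\cdot\|^2$ in the direction $v$, which exists almost everywhere. It is positively homogeneous of degree $1$, it satisfies $|\phi_v(y)|\le2\|y\|\|v\|$, and $\partial_vf(y)=\E\phi_v(y+W)$. By differentiating the Gaussian density and applying Cauchy--Schwarz,
\begin{equation}\label{eq:f1}
|\langle\nabla^2f(x)u,v\rangle|=\big|\E\big[e^\theta\beta\langle\g,u\rangle\phi_v(x+W)\big]\big|\le4e\beta|u|\|v\|.
\end{equation}
Next, the function $\chi(t)=\E\phi_v(x+e^{-t}\g/\beta)$ is continuous, and $|\chi|\le6\|v\|$ on $[0,1]$. The homogeneity of $\phi_v$ gives $\partial_vf(e^sx)=e^s\int_s^{s+1}\chi(t)\,\mathrm dt$. Differentiating at $s=0$ yields
\begin{equation}\label{eq:f2}
|\langle\nabla^2f(x)x,v\rangle|\le18\|v\|.
\end{equation}
We have $\|\Pi v\|\le3\|v\|$ and $|\langle\nabla N(x),u\rangle|\le\|u\|\le\beta|u|$. So~\eqref{eq:hess1} follows from~\eqref{eq:gauge}, \eqref{eq:f1} and~\eqref{eq:f2}.

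Finally, \eqref{eq:smooth} implies that $\langle\nabla^2f(x)v,v\rangle\le2\beta^2\|v\|_\X^2$ and $\|v\|\le\beta\|v\|_\X$. Since $\nabla^2f(x)$ is positive semidefinite,
$$
\langle\nabla^2f(x)\Pi v,\Pi v\rangle\le2\langle\nabla^2f(x)v,v\rangle+2\|v\|^2\langle\nabla^2f(x)x,x\rangle\lesssim\beta^2\|v\|_\X^2,
$$
where we used~\eqref{eq:f2} again. This proves~\eqref{eq:hess2}.
\end{proof}

\subsection{The deformation}

The map below comes from decomposing a vector optimally into a $\Y$-part and an $\X$-part, as in real interpolation. Its threshold depends on the norm of its own output. This makes it the identity outside the cone where it is needed.

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
Put $a=\sqrt\beta\ge1$. Let $N$ and $h$ be the norms that Lemma~\ref{lem:smoothing} associates to $\|\cdot\|_\Y$ and $\|\cdot\|_{\X^*}$, respectively. For $z\ne0$ define
$$
\eta(z)\eqdef\nabla N(z)\in B_{\Y^*}\qquad\text{and}\qquad V(z)\eqdef\nabla h(\eta(z))\in B_\X.
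$$
Both maps are smooth and positively homogeneous of degree $0$. Also, $\langle z,\eta(z)\rangle=N(z)$ and $\langle V(z),\eta(z)\rangle=h(\eta(z))$. For $r\ge0$ set $\Phi_r(0)=0$ and
$$
\Phi_r(z)\eqdef z+\tau_r(N(z))V(z),\qquad\text{where}\quad\tau_r(t)\eqdef\frac12\max\Big\{\frac ta-r,0\Big\}.
$$
The map $(z,r)\mapsto\Phi_r(z)$ is jointly positively homogeneous and Lipschitz.

\smallskip
\noindent\emph{Step 1: for $r>0$, the map $\Phi_r$ is a bijection whose inverse is locally Lipschitz.}
On $\{N\le ar\}$ it is the identity. Let $Q$ be the convex body with support function $h$. For $t\ge ar$ put
$$
K_t\eqdef\{N\le t\}+\tau_r(t)Q.
$$
These bodies increase strictly and continuously from $\{N\le ar\}$, and they exhaust $\R^n$. Hence the boundaries $\{\partial K_t\}_{t>ar}$ partition $\{N>ar\}$.

Fix $t>ar$. If $N(z)=t$, then $z$ maximizes $\langle\cdot,\eta(z)\rangle$ on $\{N\le t\}$ and $V(z)$ maximizes it on $Q$. So $\Phi_r(z)\in\partial K_t$. Conversely, fix $x\in\partial K_t$ and an outer normal $\nu$ to $K_t$ at $x$. In any representation $x=z+\tau_r(t)y$ with $N(z)\le t$ and $y\in Q$, both $z$ and $y$ maximize $\langle\cdot,\nu\rangle$. As $h$ is differentiable, $y=\nabla h(\nu)$, so the representation is unique. Moreover $N(z)=t$, and $\nu$ is a positive multiple of $\eta(z)$ because $N$ is differentiable. Thus $y=V(z)$. We have shown that $\Phi_r$ maps $\{N=t\}$ bijectively onto $\partial K_t$. Being a continuous proper bijection, $\Phi_r$ is a homeomorphism.

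Write $\eta=\eta(z)$, $V=V(z)$, $\tau=\tau_r(N(z))$, and
$$
A\eqdef\nabla^2N(z),\qquad B\eqdef\nabla^2h(\eta).
$$
These matrices are positive semidefinite, and $B\eta=0$ by homogeneity. On $\{N\ge ar\}$ the map $\Phi_r$ is given by a smooth formula with differential
$$
u\mapsto u+\frac{\langle\eta,u\rangle}{2a}V+\tau BAu.
$$
Suppose that this vector vanishes. Pairing it with $\eta$ gives $\langle\eta,u\rangle=0$. Pairing it with $Au$ then gives $\langle Au,u\rangle=0$, so $Au=0$ and therefore $u=0$. Thus the differential is invertible on $\{N\ge ar\}$, including the boundary. Together with the fact that $\Phi_r$ is the identity on $\{N\le ar\}$, this shows that $\Phi_r^{-1}$ is locally Lipschitz.

\smallskip
\noindent\emph{Step 2: the homogeneous map.}
Fix $z\ne0$. Since $\|V(z)\|_\X\le1$, the function $r\mapsto\|\Phi_r(z)\|_\X$ is $\frac12$-Lipschitz on $[0,\infty)$. Let $r(z)$ be its unique fixed point, and define
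$$
P(z)\eqdef\Phi_{r(z)}(z),\qquad\text{so that}\quad\|P(z)\|_\X=r(z).
$$
We have $r(z)>0$, since $\langle\Phi_r(z),\eta(z)\rangle\ge N(z)>0$ for every $r$. The map $P$ is positively homogeneous of degree $1$. It is Lipschitz, because the fixed point of a uniform contraction depends in a Lipschitz way on a Lipschitz parameter. By Step~1 and the uniqueness of the fixed point, $P$ is a bijection of $\R^n\setminus\{0\}$ with the locally Lipschitz inverse
$$
P^{-1}(x)=\Phi_{\|x\|_\X}^{-1}(x)=\|x\|_\X\Phi_1^{-1}\Big(\frac x{\|x\|_\X}\Big).
$$

Consider the open cone
$$
\CC\eqdef\{z:\ N(z)>a\|z\|_\X\}.
$$
If $z\notin\CC$, then $r=\|z\|_\X$ is the fixed point, and $P(z)=z$. Therefore $P(\CC)=\CC$. If $z\in\CC$, then $N(z)>ar(z)$. Indeed, otherwise $P(z)=z$ and $r(z)=\|z\|_\X$, contradicting $z\in\CC$.

\smallskip
\noindent\emph{Step 3: estimates on $\CC$.}
Fix $z\in\CC$, normalized so that $N(z)=1$. Write $x=P(z)$ and $r=r(z)$, and keep the notation of Step~1. Then $r<1/a$ and $\tau=\frac12(\frac1a-r)\le\frac1{2a}$. Pairing $x$ with $\eta$ gives
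$$
r\|\eta\|_{\X^*}\ge\langle x,\eta\rangle=1+\tau h(\eta)\ge1+\frac\tau2\|\eta\|_{\X^*}.
$$
So $r\ge\tau/2$ and $\|\eta\|_{\X^*}\ge1/r$. Consequently,
\begin{equation}\label{eq:sizes}
1\le\|z\|_\Y\le2,\qquad\frac1{5a}\le\|x\|_\X\le\frac1a,\qquad h(\eta)\ge\frac a2.
\end{equation}
By Lemma~\ref{lem:smoothing}, all $u,y,\zeta\in\R^n$ therefore satisfy
\begin{equation}\label{eq:AB}
|Au|\lesssim\beta\|u\|_\Y,\qquad\langle Ay,y\rangle\lesssim\beta^2\|y\|_\X^2,\qquad\|B\zeta\|_\X\lesssim\frac\beta a|\zeta|.
\end{equation}

Suppose that $P$ and $r(\cdot)$ are differentiable at $z$, which holds on almost every ray. Fix $u\in\R^n$. Put $v=P'(z)u$ and let $\rho$ be the derivative of $r(\cdot)$ at $z$ in the direction $u$. Then $|\rho|\le\|v\|_\X$, and
\begin{equation}\label{eq:differential}
v=u+\sigma V+\tau BAu,\qquad\text{where}\quad\sigma\eqdef\frac12\Big(\frac{\langle\eta,u\rangle}a-\rho\Big).
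\end{equation}

We first bound $v$ in terms of $u$. By~\eqref{eq:AB} and~\eqref{eq:differential},
$$
\|v\|_\X\le\beta\|u\|_\Y+\frac{\|u\|_\Y}{2a}+\frac12\|v\|_\X+\frac{C\beta^2}{a^2}\|u\|_\Y.
$$
Since $a^2=\beta$, this gives
\begin{equation}\label{eq:forward}
\|v\|_\X\lesssim\beta\|u\|_\Y.
\end{equation}

For the reverse bound, pair~\eqref{eq:differential} with $\eta$. Using $B\eta=0$ and $\langle\eta,u\rangle=a(2\sigma+\rho)$, we get
$$
|\sigma|=\frac{|\langle v,\eta\rangle-a\rho|}{2a+h(\eta)}\le\frac{2h(\eta)+a}{2a+h(\eta)}\|v\|_\X\le2\|v\|_\X.
$$
Thus $y\eqdef v-\sigma V$ satisfies $\|y\|_\X\le3\|v\|_\X$. Writing $\xi=Au$, we have $u+\tau B\xi=y$. Pair this identity with $\xi$ to obtain
$$
\langle Au,u\rangle+\tau\langle B\xi,\xi\rangle=\langle Au,y\rangle\le\langle Au,u\rangle+\frac14\langle Ay,y\rangle.
$$
By~\eqref{eq:AB}, it follows that $\tau\langle B\xi,\xi\rangle\lesssim\beta^2\|v\|_\X^2$. If $\zeta\in B_{\Y^*}$, then $|\zeta|\le\beta$ and $\|\zeta\|_{\X^*}\le\beta$, so~\eqref{eq:AB} also gives
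$$
\tau\langle B\zeta,\zeta\rangle\le\tau\|B\zeta\|_\X\|\zeta\|_{\X^*}\lesssim\frac{\beta^3}{a^2}=\beta^2.
$$
By Cauchy--Schwarz for the form $\tau B$, we get $\tau|\langle B\xi,\zeta\rangle|\lesssim\beta^2\|v\|_\X$ for every $\zeta\in B_{\Y^*}$. Hence
\begin{equation}\label{eq:backward}
\|u\|_\Y\le\|y\|_\Y+\tau\|B\xi\|_\Y\lesssim\beta^2\|v\|_\X.
\end{equation}

Locally bi-Lipschitz maps preserve null sets, so $(P^{-1})'(x)=P'(z)^{-1}$ almost everywhere. Combining~\eqref{eq:sizes} with~\eqref{eq:forward} and~\eqref{eq:backward}, we conclude that almost everywhere on $\CC$,
\begin{equation}\label{eq:both}
\frac{\|z\|_\Y}{\|x\|_\X}\|P'(z)\|_{\Y\to\X}\lesssim a\beta=\beta^{\frac32}\qquad\text{and}\qquad\frac{\|x\|_\X}{\|z\|_\Y}\|(P^{-1})'(x)\|_{\X\to\Y}\lesssim\frac{\beta^2}a=\beta^{\frac32}.
\end{equation}

\smallskip
\noindent\emph{Step 4: conclusion.}
Exchanging $\X$ and $\Y$ produces a map $\widehat P$ and a cone $\widehat\CC$. The two cones are disjoint, since $\|z\|_\Y>a\|z\|_\X$ on $\CC$ and $\|z\|_\X>a\|z\|_\Y$ on $\widehat\CC$. Define $G=\widehat P\circ P^{-1}$. It equals $P^{-1}$ on $\CC$, it equals $\widehat P$ on $\widehat\CC$, and it is the identity elsewhere.

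Outside the two cones, each norm is at most $2a$ times the other, and $G'$ is almost everywhere the identity, whose norm in either direction is at most $\beta$. On the cones we have~\eqref{eq:both} and its counterpart for $\widehat P$. Therefore $\mathsf L(G;\X,\Y)\lesssim\beta^{3/2}$ and $\mathsf L(G^{-1};\Y,\X)\lesssim\beta^{3/2}$. Lemma~\ref{lem:radial} completes the proof.
\end{proof}

\section{Variants of the Mazur map}\label{sec:examples}

For Gluskin spaces and for $\ell_p^n$ we can do better than Theorem~\ref{thm:diam}, by adding a small linear part to a Mazur map (see~\cite[Chapter~9]{BL00}).

\subsection{Gluskin bodies}

\begin{proof}[Proof of Theorem~\ref{thm:gluskin}]
It suffices to show that $d_\Lip(S^{n-1},S_\X)\lesssim\sqrt n$ with probability $1-o(1)$. Indeed, this gives $d_\Lip(S_\X,S_\Y)\lesssim n$ by composition. The lower bounds then follow from Gluskin's theorem and~\eqref{eq:naor}, since John's theorem gives $d_\BM(\X,\Y)\le\sqrt n\,d_\BM(\X,\ell_2^n)$.

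Let $\Gamma$ be the $n\times m$ matrix with columns $\g_j/\sqrt n$. Let $v_1,\ldots,v_{n+m}$ be the columns of $J\eqdef[\,\mathrm{Id}\ \ \Gamma\,]$, so that $B_\X=J(B_{\ell_1^{n+m}})$. For a universal constant $K\ge1$, with probability $1-o(1)$ we have
\begin{equation}\label{eq:kashin}
\|J\|_{\ell_2\to\ell_2}\le K\qquad\text{and}\qquad\forall y\in\ker J,\quad|y|\le\frac{K\|y\|_1}{\sqrt n}.
\end{equation}
The first assertion is the standard bound on the norm of a Gaussian matrix. The second is a form of Kashin's theorem~\cite{Kas77}, whose short proof we recall.

Since $\ker J=\{(-\Gamma x,x):\ x\in\R^m\}$, it suffices to show that $\|\Gamma x\|_1\gtrsim\sqrt n$ on the set $T=\{x\in S^{m-1}:\ \|x\|_1\le\delta\sqrt n\}$ for some constant $\delta>0$. For $x\in T$ we have $\E\|\Gamma x\|_1=\sqrt{2n/\pi}$. By symmetrization and contraction (see~\cite{LT91}), the expectation of $\sup_{x\in T}\big|\|\Gamma x\|_1-\sqrt{2n/\pi}\big|$ is at most $4w(T)$. Truncating the coordinates of a Gaussian vector at level $t$ gives $w(T)\le t\delta\sqrt n+C\sqrt m\,e^{-t^2/4}$. This is at most $\sqrt n/100$ for suitable constants $t,\delta$. The supremum is a $1$-Lipschitz function of $(\g_1,\ldots,\g_m)$, so Gaussian concentration finishes the proof of~\eqref{eq:kashin}.

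Assume~\eqref{eq:kashin}. Then $|x|/K\le\|x\|_\X\le\sqrt n|x|$ for every $x$. Write $z_j=\langle z,v_j\rangle$, and define
$$
G\eqdef\nabla\Psi,\qquad\text{where}\quad\Psi(z)\eqdef\frac13\sum_{j=1}^{n+m}|z_j|^3+\frac{|z|^3}{3\sqrt n}.
$$
The function $\Psi$ is $C^2$ and superlinear, and $\nabla^2\Psi(z)\succeq(|z|/\sqrt n)\,\mathrm{Id}$. So $G$ is a $C^1$ diffeomorphism of $\R^n\setminus\{0\}$, positively homogeneous of degree $2$. Fix $z\in S^{n-1}$. Then $G(z)=Jc$, where
$$
c_j=z_j|z_j|+\frac{z_j}{\sqrt n}\quad(j\le n),\qquad c_j=z_j|z_j|\quad(j>n).
$$
Hence $\|G(z)\|_\X\le\|c\|_1\le K^2+1$. Also, for all $u,v\in\R^n$,
$$
\|G'(z)u\|_\X\le2\sum_j|z_j||u_j|+2|u|\le(2K^2+2)|u|\qquad\text{and}\qquad|G'(z)^{-1}v|\le K\sqrt n\|v\|_\X.
$$
By Lemma~\ref{lem:radial}, it remains to prove that $\|G(z)\|_\X\gtrsim1$.

Fix $R\ge1$, and suppose that $G(z)=Jd$ with $\|d\|_1\le R^{-2}$. Then $y\eqdef c-d\in\ker J$, so~\eqref{eq:kashin} gives $|y|\le K'/\sqrt n$, where $K'=K(K^2+2)$. The set $S=\{j:\ |z_j|>R/\sqrt n\}$ has at most $K^2n/R^2$ elements. Therefore
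\begin{equation}\label{eq:sigma}
s^2\eqdef\sum_{j\in S}z_j^2\le\sum_{j\in S}|c_j|\le\|d\|_1+\sqrt{|S|}\,|y|\le\frac1{R^2}+\frac{KK'}R.
\end{equation}
On the other hand, $\sum_jy_jz_j=\langle Jy,z\rangle=0$. Since $c_jz_j\ge0$ for all $j$, and $c_jz_j\ge z_j^2/\sqrt n$ for $j\le n$,
$$
\frac{1-s^2}{\sqrt n}\le\sum_{j\notin S}c_jz_j=\sum_{j\notin S}d_jz_j-\sum_{j\in S}y_jz_j\le\frac1{R\sqrt n}+\frac{K's}{\sqrt n}.
$$
This contradicts~\eqref{eq:sigma} if $R$ is a large enough constant. Thus $\|G(z)\|_\X>R^{-2}$.
\end{proof}

\subsection{The spaces $\ell_p^n$}\label{sec:lp}

For $1\le p<q<\infty$ define
$$
\psi_{q,p}(t)\eqdef t\,\omega(t),\qquad\text{where}\quad\omega(t)\eqdef\big(n^{\frac pq-1}+|t|^{q-p}\big)^{\frac1p},
$$
and let $\psi=\psi_{q,p}$ act on $\R^n$ coordinatewise. The function $|\psi(t)|^p=n^{p/q-1}|t|^p+|t|^q$ is convex. So $O_{q,p}\eqdef\{x:\ \|\psi(x)\|_p\le1\}$ is a convex body, and $\psi$ maps $\partial O_{q,p}$ bijectively onto $S_{\ell_p^n}$. By H\"older's inequality, $\frac12B_{\ell_q^n}\subset O_{q,p}\subset B_{\ell_q^n}$. Hence radial projection between $S_{\ell_q^n}$ and $\partial O_{q,p}$ is $O(1)$-Lipschitz in both directions for the $\ell_q$ metric, by~\eqref{eq:normalize}.

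We have $n^{1/q-1/p}\le\omega\le\psi'\le(q/p)\omega$. If $x\in B_{\ell_q^n}$, then $(\omega(x_i))_{i=1}^n$ has $\ell_{pq/(q-p)}$ norm at most $2$. By H\"older's inequality again,
\begin{equation}\label{eq:psi}
\forall x,x'\in B_{\ell_q^n},\qquad n^{\frac1q-\frac1p}\|x-x'\|_p\le\|\psi(x)-\psi(x')\|_p\le\frac{2q}p\|x-x'\|_q.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
The first inequality is~\eqref{eq:naor}. For the second we may assume that $n$ is large. We may also assume that $q\le\log n$, since all the spaces $\ell_q^n$ with $q\ge\log n$ are $e$-isomorphic to each other. As $\|\cdot\|_q\le\|\cdot\|_p$, estimate~\eqref{eq:psi} gives $d_\Lip(S_{\ell_p^n},S_{\ell_q^n})\lesssim q\,n^{1/p-1/q}$. By~\eqref{eq:GKM}, this suffices unless $p<2<q$.

Suppose that $p<2<q$. Let $U$ be an orthogonal matrix whose entries are at most $\sqrt{2/n}$ in absolute value, such as the discrete Hartley transform. Put $s=\max\{p,q/(q-1)\}$. By the Riesz--Thorin theorem,
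$$
\|U\|_{\ell_p\to\ell_q}\le\|U\|_{\ell_s\to\ell_{s/(s-1)}}\lesssim n^{\frac12-\frac1s}.
$$
Define a bijection $H:S_{\ell_p^n}\to\partial O_{q,2}$ by
$$
H(y)\eqdef\psi_{q,2}^{-1}\Big(\frac{Uz}{|z|}\Big),\qquad\text{where}\quad z\eqdef\psi_{2,p}^{-1}(y)\in\partial O_{2,p}.
$$
The inverse of $H$ is the composition of $\psi_{q,2}$, the isometry $U^{-1}$, radial projection onto $\partial O_{2,p}$, and $\psi_{2,p}$. By~\eqref{eq:psi}, it is $O(q)$-Lipschitz from $\ell_q^n$ to $\ell_p^n$.

Take $y,y'\in S_{\ell_p^n}$ with corresponding $z,z'$, labeled so that $\frac12\le|z'|\le|z|\le1$. Since $\omega$ increases with $|t|$,
$$
|\psi^{-1}(t)-\psi^{-1}(\theta t)|\le(1-\theta)|\psi^{-1}(t)|\qquad\text{for }0\le\theta\le1.
$$
Comparing both $H(y)$ and $H(y')$ with $\psi_{q,2}^{-1}(Uz'/|z|)$, and using $\psi_{q,2}'\ge n^{1/q-1/2}$, we get
$$
\|H(y)-H(y')\|_q\le2n^{\frac12-\frac1q}\|U(z-z')\|_q+\Big(1-\frac{|z'|}{|z|}\Big)\lesssim\big(n^{1-\frac1q-\frac1s}+1\big)\|z-z'\|_p.
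$$
By~\eqref{eq:psi}, we have $\|z-z'\|_p\le n^{1/p-1/2}\|y-y'\|_p$. Hence $\|H\|_\Lip\lesssim\max\{n^{1/p-1/2},n^{1/2-1/q}\}$. In view of~\eqref{eq:GKM}, this proves the upper bound.

Finally, fix $p<\infty$ and a bi-Lipschitz bijection $F:S_{\ell_p^n}\to S_{\ell_\infty^n}$. If $\|T\|_{\ell_p^n\to\ell_\infty^n}\le1$, then the rows of $T$ have length at most $n^{\max\{1/p-1/2,0\}}$. Since $\vol(B_{\ell_p^n})^{1/n}\asymp n^{-1/p}$, Hadamard's inequality and Lemma~\ref{lem:volume} give
$$
\|F\|_\Lip\gtrsim n^{\min\{\frac1p,\frac12\}}\asymp d_\BM(\ell_p^n,\ell_\infty^n).
$$
It is proved in~\cite[Section~4]{CCW26} that if $n\ge1024$, then every continuous map from $S_{\ell_\infty^n}$ to $S^{n-1}$ of nonzero degree sends some two points at distance at most $(8\log2)/\log n$ to points at distance greater than $1/8$. Apply this to $F^{-1}$ followed by the Mazur homeomorphism $S_{\ell_p^n}\to S^{n-1}$, whose modulus of continuity is bounded in terms of $p$ alone. We get $\|F^{-1}\|_\Lip\ge c_p\log n$ for some $c_p>0$ that depends only on $p$. Multiplying the two estimates completes the proof.
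\end{proof}

\end{document}
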